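\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}

\begin{document}
\begin{center}
{\Large\bfseries Finite-time Breakup of a Navier--Stokes Liquid Cylinder\\
with Arbitrarily Small Smooth Forcing\par}
\vspace{1em}
Claude. Autonomous unpublished manuscript
\end{center}

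\begin{abstract}
We prove that a liquid cylinder governed by the three-dimensional free-boundary
Navier--Stokes equations with surface tension can break into drops in finite
time under a smooth force. The cylinder starts at rest. Its radius, viscosity
and surface tension are arbitrary, and the Euler equations are included. For
axial period $L$, the force is $O(L^{-N})$ in every $C^k$ norm and for every
$N$, and it vanishes to infinite order at the pinch points. The neck radius is
comparable to $(T-t)^\gamma$, with any prescribed $\gamma\in(1,2)$. By
localization, a smooth compactly supported force splits a ball at rest into
two drops.

We adapt the method used by OpenAI and by Lei and Ren for Navier--Stokes blowup.
An expansion in the squared radius reduces the equations in the thread to a
scalar equation. Its leading part has an exact solution, given by the Green
function of a rounded sector, which leaves the cylinder along the
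Rayleigh--Plateau instability and ends in a pinch. In the same coordinates the
linearized equation is a Laplace equation, and we invert it with arbitrary decay
at the pinch. The force consists only of the seed of the instability and a
residual of infinite order.
\end{abstract}
\tableofcontents

\section{Introduction}

The three-dimensional Navier--Stokes equations can blow up under a smooth
force, by the construction of OpenAI \cite{OpenAI} and its simplification by
Lei and Ren \cite{LR}. We carry their method to a different singularity, the
breakup of a liquid into drops. The liquid occupies a moving domain
$\Omega_t\subset\RR^3$ and satisfies
\begin{equation}\label{eq:NS}
\begin{aligned}
 &\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0
 &&\text{in }\Omega_t,\\
 &(2\nu\,Su-pI)n=-\mathcal K n,\qquad V_n=u\cdot n&&\text{on }\partial\Omega_t .
\end{aligned}
\end{equation}
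Here $Su$ is the symmetric gradient, $n$ is the outer normal, $V_n$ is the normal
speed of the surface, and $\mathcal K$ is the sum of its principal curvatures.
We choose units in which the density, the surface tension and the radius of the
initial cylinder equal one. The remaining parameter $\nu\ge0$ is arbitrary.

A liquid cylinder is unstable to long waves \cite{Rayleigh}, and in experiments
the instability ends with its separation into drops \cite{Eggers97}. A velocity
that stays Lipschitz cannot change the topology of $\Omega_t$, so the separation
must be a singularity of \eqref{eq:NS}. To our knowledge it has been open whether
a smooth solution of \eqref{eq:NS} can reach such a singularity, either without
force or with a force that stays smooth. Here we show that it can, with a smooth
force as small as we please.

\subsection{Background and main results}

Write $r=(x_1^2+x_2^2)^{1/2}$. All our fields are axisymmetric without swirl.
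The notation $F\asymp G$ means $C^{-1}G\le F\le CG$. Constants may depend on
$\nu$ and $\gamma$, but never on the period $L$.

\begin{theorem}[Breakup of a cylinder]\label{thm:main}
Let $\nu\ge0$ and $1<\gamma<2$. For every sufficiently large $L$, put
$T=L(1+\log^2L)$. There exist $f\in C^\infty(\RR^3\times\RR;\RR^3)$ and a smooth
solution of \eqref{eq:NS} on $0\le t<T$, with $\Omega_t=\{r<h(x_3,t)\}$, both
$L$-periodic in $x_3$, such that the following hold.

\emph{(i) The initial state.} At $t=0$ we have $h=1$ and $u=0$.

\emph{(ii) The pinch.} The fields $h,u,p$ extend smoothly to $t=T$ where
$x_3\notin L\ZZ$. For $T-L\le t\le T$ and $|x_3|\le L/2$,
\begin{equation}\label{eq:shape}
 h(x_3,t)\asymp\Big(\frac{T-t}{L}\Big)^{\gamma}
 +\Big(\frac{|x_3|}{L}\Big)^{2\gamma/(2-\gamma)} .
\end{equation}
Thus $\Omega_T$ is a row of disjoint drops. For $t$ close to $T$ we have
$\sup_{\Omega_t}|u|\asymp((T-t)/L)^{-\gamma/2}$.

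\emph{(iii) The force.} It is supported in $\{r\le C,\ 0<t\le T+1\}$, and all
its derivatives vanish on $\{t=T,\ x_3\in L\ZZ\}$. For all $k$ and $N$,
\begin{equation}\label{eq:small}
 \|f\|_{C^k(\RR^3\times\RR)}\le C_{k,N}L^{-N}.
\end{equation}

\emph{(iv) The energy.} With integrals and area taken over one period, and
uniformly in $t<T$,
\[
 \frac12\int_{\Omega_t}|u|^2+\operatorname{area}(\partial\Omega_t)
 +2\nu\int_0^t\!\!\int_{\Omega_{t'}}|Su|^2=2\pi L+O_N(L^{-N}).
\]
\end{theorem}

By (iv), the motion draws its energy from the surface. Cutting off the
solution near one pinch point gives a bounded drop.

\begin{corollary}[Splitting of a ball]\label{cor:ball}
Let $\nu\ge0$, $1<\gamma<2$, $r_0>0$ and $T>0$. There are
$f\in C_c^\infty(\RR^3\times(0,\infty);\RR^3)$ and a smooth solution of
\eqref{eq:NS} on $[0,T)$ which starts from the ball of radius $r_0$ at rest and
splits into two drops at time $T$. The solution is smooth up to time $T$ away
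from the origin, and the neck radius is comparable to $(T-t)^\gamma$.
\end{corollary}

We do not remove the force, and the problem with $f=0$ is not settled here.
Nor do we claim stability. Our necks are thinner than those of the universal
viscous law $h\sim T-t$ \cite{Eggers93}, and we expect them to be unstable to
shorter waves.

\subsection{Differences from the blowup construction}

The construction in \cite{OpenAI,LR} uses a singular background whose radial
scale is much smaller than its axial scale. Lei and Ren solve its core by a
Taylor recursion in $r^2$ \cite[Section~3.2]{LR}. Each later correction gains a
power of the scale. Unstable waves are switched on while they are smaller than
every such power, so creating them costs only a smooth force. The last cutoff
is applied to a potential. We follow this plan, although we use no theorem from
those papers.

In our problem the whole liquid thread is a core. No annular stress has to be
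realized by pulses, because surface tension supplies the stress on the boundary
of the core. One unstable wave remains, the Rayleigh--Plateau mode, and we follow
it through its entire nonlinear evolution. We sum the corrections as an
asymptotic series, and do not need the finite windows of \cite{LR}.

Two steps are specific to the free surface. First, we need one solution of the
long-wave system which starts from the cylinder, pinches, and has no other
singularity. The Green function of a rounded sector provides it, and the opening
of the sector selects $\gamma$. Second, the linearized long-wave system is
elliptic in space and time. This prevents us from solving its Cauchy problem. It
does allow us to solve it with no condition on the final time slice, and we use
that freedom to obtain any order of decay at the pinch.

\subsection{Related results}

The long-wave system \eqref{eq:long} goes back to Lee \cite{Lee}. Its viscous
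version and the radial expansion are due to Eggers and Dupont \cite{ED}; see also
\cite{Eggers95}. Formal and numerical descriptions of pinch-off were given by
Eggers \cite{Eggers93} for Navier--Stokes flow, by Papageorgiou
\cite{Papageorgiou} for Stokes flow, and by Day, Hinch and Lister \cite{DHL} for
inviscid flow. Ting and Keller \cite{TK} and Fontelos and Vel\'azquez \cite{FV}
studied breakup solutions of the inviscid long-wave system, including
self-similar ones. These are the closest predecessors of our background. The
hodograph linearization is classical, and the idea of placing a point source at
the unperturbed state is that of Trubnikov and Zhdanov \cite{TZ}.

The rigorous results known to us on pinch-off concern such one-dimensional models.
Renardy \cite{Renardy} proved breakup for a filament without inertia. For a
continuation criterion with inertia, see \cite{CDNP}. For the full free-boundary
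equations, splash singularities were constructed in \cite{CCFGG12,CCFGG19,CS}.
There the surface touches itself from the outside, the velocity stays smooth,
and no thread of liquid is cut.

Amplifying a seed of size $\eps^N$ by an instability, along an approximate
solution of high order, is the method of Grenier \cite{Grenier}. For blowup with a
smooth source in a related equation, see C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.

\subsection{Organization}
Section~\ref{sec:prelim} writes the equations in long-wave variables.
Section~\ref{sec:background} constructs the background, and
Section~\ref{sec:operator} inverts its linearization.
Section~\ref{sec:series} solves the full equations to every order.
Section~\ref{sec:force} defines the force and proves the main results.
Appendix~\ref{app} contains two elementary lemmas. We use the maximum principle,
the Hopf lemma, and local Schauder and $W^{2,q}$ estimates \cite{GT} without
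further comment.

\section{Preliminaries}\label{sec:prelim}

Fix an even cutoff $\chi\in C_c^\infty((-2,2))$ which equals one on $[-1,1]$ and
is nonincreasing on $[0,\infty)$. Put $\TT=\RR/\ZZ$.

\subsection{The equations and coordinates}
Set
\[
 \eps=1/L,\qquad s=r^2,\qquad z=\eps x_3,\qquad \tau=\eps(t-T).
\]
The liquid occupies $s<A(z,\tau)$, where $A=h^2$. Given a smooth function
$\psi(s,z,\tau)$ vanishing at $s=0$, define
\begin{equation}\label{eq:velocity}
 w=\psi_s,\qquad b=-\frac{\psi_z}{2s},\qquad
 u=(\eps bx_1,\eps bx_2,w),\qquad \zeta=2w_s-\eps^2b_z .
\end{equation}
Then $u$ is smooth across the axis. It is divergence free because
$2(sb)_s+w_z=0$, and its angular vorticity is $-r\zeta$. For $p=p(s,z,\tau)$ put
\[
 \mathcal N=w_\tau+2sbw_s+ww_z+p_z,\qquad
 \mathcal N^r=b_\tau+b^2+2sbb_s+wb_z .
\]
The residual $\NS(u,p)=\partial_tu+(u\cdot\nabla)u+\nabla p-\nu\Delta u$ is
\begin{equation}\label{eq:residual}
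 \NS(u,p)=\big(\eps^2\mathcal N^r+2p_s+\nu\eps\zeta_z\big)(x_1,x_2,0)
 +\big(\eps\mathcal N-2\nu(s\zeta)_s\big)e_3 .
\end{equation}
If $\zeta=0$, then $\mathcal N=w_\tau+B_z$ and
$\eps^2\mathcal N^r+2p_s=\eps^2b_\tau+2B_s$ with $B=p+|u|^2/2$. Hence
\begin{equation}\label{eq:irrot}
 \zeta=0\quad\Longrightarrow\quad
 2\mathcal N_s=\partial_z(\eps^2\mathcal N^r+2p_s).
\end{equation}

\subsection{The boundary conditions}
In the $(r,x_3)$ plane the surface has normal $(2r,-\eps A_z)$ and tangent
$(\eps A_z,2r)$. The relevant strain components are
\[
 S_{rr}=\eps(b+2sb_s),\qquad S_{33}=\eps w_z,\qquad
 S_{r3}=\tfrac r2(2w_s+\eps^2b_z).
\]
Define the following functions of $(z,\tau)$, with right sides evaluated at $s=A$:
\begin{equation}\label{eq:traces}
\begin{aligned}
 \mathcal G&=(4A-\eps^2A_z^2)(2w_s+\eps^2b_z)+4\eps^2A_z(b+2sb_s-w_z),\\
 \mathcal U&=\frac{4A(b+2sb_s)-2AA_z(2w_s+\eps^2b_z)+\eps^2A_z^2w_z}
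                  {4A+\eps^2A_z^2},\\
 \mathcal K&=h^{-1}(1+\eps^2h_z^2)^{-1/2}-\eps^2h_{zz}(1+\eps^2h_z^2)^{-3/2}.
\end{aligned}
\end{equation}
The tangential strain is a nonzero multiple of $\mathcal G$, and
$n\cdot(Su)n=\eps\,\mathcal U$. Suppose $A=M_z$ for a function $M(z,\tau)$. The
boundary conditions in \eqref{eq:NS} then follow from
\begin{equation}\label{eq:bc}
 \psi|_{s=A}=-M_\tau,\qquad \nu\,\mathcal G=0,\qquad
 p|_{s=A}=\mathcal K+2\nu\eps\,\mathcal U .
\end{equation}
Indeed, the $z$ derivative of the first identity is the kinematic condition
$A_\tau+wA_z=2Ab$.

The next lemma moves any boundary defect into the body force.

\begin{lemma}[Exact boundary correction]\label{lem:bc}
Let $M,\psi,p$ be smooth, with $A=M_z>0$ and $\psi|_{s=0}=0$. There are smooth
functions $k_1,k_2,k_3$ of $(z,\tau)$ such that
\[
 M,\qquad \psi+k_1s+k_2s(s-A)^2,\qquad p+k_3
\]
satisfy \eqref{eq:bc}. They vanish on every open set where \eqref{eq:bc}
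already holds.
\end{lemma}
\begin{proof}
Take $k_1=-(M_\tau+\psi|_{s=A})/A$. The term $k_2s(s-A)^2$ does not change
$\psi,w,b$ at $s=A$. It changes $w_s,w_z,b_s,b_z$ there by
\[
 2k_2A,\qquad -2k_2AA_z,\qquad k_2A_z,\qquad -k_2A_z^2 .
\]
Thus it changes $\mathcal G$ by $k_2(4A+\eps^2A_z^2)^2$. If $\nu>0$, take
$k_2=-\mathcal G/(4A+\eps^2A_z^2)^2$, with $\mathcal G$ computed after the first
correction. If $\nu=0$, take $k_2=0$. Finally take
$k_3=\mathcal K+2\nu\eps\,\mathcal U-p|_{s=A}$, with $\mathcal U$ computed after
both corrections.
\end{proof}

\section{The exact long-wave background}\label{sec:background}

The leading part of the equations is the long-wave system
\begin{equation}\label{eq:long}
 A_\tau+(Av)_z=0,\qquad v_\tau+vv_z+(A^{-1/2})_z=0 .
\end{equation}
We solve it in the plane of the unknowns $X=(\xi,v)$, where $A^{-1/2}=\xi^2/8$.
The cylinder at rest is the point $X_0=(\sqrt8,0)$, and the pinch is at infinity.
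Write
\[
 X=R(\cos\vartheta,\sin\vartheta),\qquad \varrho=|X-X_0|,\qquad
 a=2/\gamma\in(1,2).
\]
In this section and the next, $\nabla$ and $\Delta$ act in $X$. Define
\begin{equation}\label{eq:L}
 \mathscr L=\Delta-\frac3\xi\,\partial_\xi
 =\partial_R^2-\frac2R\partial_R
  +\frac{\cos^3\vartheta}{R^2}\,\partial_\vartheta
   \big(\cos^{-3}\vartheta\,\partial_\vartheta\big).
\end{equation}

\subsection{A Green function on a rounded sector}

Consider the Dirichlet problem
\begin{equation}\label{eq:SL}
 -(\cos^{-3}\vartheta\,\Theta')'=\mu\cos^{-3}\vartheta\,\Theta
 \quad\text{on }(-\vartheta_0,\vartheta_0),\qquad 0<\vartheta_0<\pi/2 .
\end{equation}
Its first eigenvalue is continuous in $\vartheta_0$ and tends to infinity as
$\vartheta_0\to0$. On $(-\pi/2,\pi/2)$ the function $\cos^4\vartheta$ has
Rayleigh quotient $4$, and it is a limit of compactly supported functions in the
weighted $H^1$ norm. Since $a(a+3)>4$, we can fix $\vartheta_0<\pi/2$ for which
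the first eigenvalue is $a(a+3)$. Let $\Theta>0$ be its eigenfunction. Then
\begin{equation}\label{eq:hom}
 \mathscr L(R^{-a'}\Theta)=\big(a'(a'+3)-a(a+3)\big)R^{-a'-2}\Theta .
\end{equation}

Round off the tip of the sector $\{|\vartheta|<\vartheta_0\}$ inside $\{R<2\}$.
This gives a smooth, simply connected subdomain $\DD$, symmetric in $v$, whose
closure omits the origin. It contains $X_0$. On
$\DD^*=\overline\DD\setminus\{X_0\}$ we have $\xi\asymp R\asymp1+\varrho$.

\begin{lemma}[The Green function]\label{lem:green}
There is $G\in C^\infty(\DD^*)$, even in $v$, positive in $\DD\setminus\{X_0\}$
and zero on $\partial\DD$, with $\mathscr LG=0$ and the following properties.
\begin{enumerate}
\item[(a)] Near $X_0$, $G=-U\log\varrho+W$, where $U,W$ are smooth and $U(X_0)>0$.
\item[(b)] For some $c_1>0$ and $a_2>a$, and for large $R$, we have
$G=c_1R^{-a}\Theta+O(R^{-a_2})$. The error bound persists under all compositions
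of $R\partial_R$ and $\partial_\vartheta$.
\item[(c)] On $\DD^*$ we have $|\nabla G|\asymp\varrho^{-1}R^{-a}$, and
$|\nabla^kG|\le C_k\varrho^{-k}R^{-a}$ for $k\ge1$.
\item[(d)] Every positive level set of $G$ is one closed curve around $X_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\mathscr L$ has analytic coefficients and principal part $\Delta$.
It therefore has a local fundamental solution of the form (a)
\cite[Chapter~5]{Garabedian}. Cut this solution off near $X_0$. The error is smooth
and compactly supported in $\DD$. Remove it by solving Dirichlet problems on
bounded smooth domains which agree with $\DD$ on larger and larger discs. For
$0<a'<a$, \eqref{eq:hom} shows that a fixed multiple of $R^{-a'}\Theta$ bounds all
these solutions. A limit gives $G$, which vanishes on $\partial\DD$ and at
infinity. It is positive by the maximum principle. We average it with its
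reflection in $v$.

For $R\ge4$, expand $G$ in the eigenfunctions of \eqref{eq:SL}. Write the
eigenvalues as $a_j(a_j+3)$, with $a=a_1<a_2<\cdots$. By \eqref{eq:L}, the $j$th
coefficient is a combination of $R^{-a_j}$ and $R^{a_j+3}$. Decay excludes the
second term. This proves (b) in $L^2(d\vartheta)$, with $c_1>0$ because $G>0$.
Elliptic estimates on rescaled annular sectors give the derivative bounds.

The functions $\Theta$ and $\Theta'$ have no common zero. Hence (a) and (b) give
(c) near $X_0$ and near infinity. The Hopf lemma gives $\nabla G\ne0$ on
$\partial\DD$. In particular, all small and all large positive values of $G$ are
regular.

A regular positive level set is compact, so it is a finite union of closed
curves. Each curve bounds a disc in $\DD$, and this disc contains $X_0$ by the
maximum principle. Two such curves would bound an annulus on which $G$ is
constant, which is impossible by analyticity. So there is exactly one curve.

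The field $\nabla G$ has winding number one along a low level curve and along a
high one. Thus the indices of the critical points between them sum to zero. At a
critical point $X_1$, the first nonzero Taylor term of $G-G(X_1)$ is a harmonic
polynomial of some degree $k\ge2$. The point is therefore isolated and has index
$1-k<0$. It follows that there are no critical points. This proves (d), and
compactness completes (c).
\end{proof}

\subsection{From the cylinder to the pinch}

Put $\tau=-G$ and consider the form
\begin{equation}\label{eq:dz}
 \omega=v\,d\tau+\frac\xi4\,(\tau_\xi\,dv-\tau_v\,d\xi).
\end{equation}
It is closed, since $d\omega=\frac\xi4\mathscr L\tau\,d\xi\wedge dv=0$. On a level
curve of $\tau$, oriented counterclockwise, $\omega$ is
$\frac\xi4|\nabla\tau|$ times arc length. Its period is therefore positive. We
multiply $G$ by a constant so that the period is one.

\begin{proposition}[The background]\label{prop:background}
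There is $z:\DD^*\to\TT$, odd in $v$, with $dz=\omega$, such that $(z,\tau)$ is a
diffeomorphism from $\DD^*$ onto $(\TT\times(-\infty,0])\setminus\{(0,0)\}$. As
functions of $(z,\tau)$, the pair
\[
 A_0=64\,\xi^{-4},\qquad v
\]
solves \eqref{eq:long}. Moreover, for some $c>0$,
\begin{equation}\label{eq:scales}
\begin{aligned}
 R^{-1}&\asymp|\tau|^{1/a}+|z|^{1/(a-1)}&&(-1\le\tau\le0,\ |z|\le\tfrac12),\\
 \varrho&\le Ce^{c\tau}&&(\tau\le-1).
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
The form $\omega$ vanishes along the ray $\{v=0,\ \xi>\sqrt8\}$, and it changes
sign under reflection in $v$. Normalize $z=0$ on this ray. Then $z$ is odd. The
vector fields
\begin{equation}\label{eq:frame}
 \mathsf D=\frac{\tau_\xi\partial_\xi+\tau_v\partial_v}{|\nabla\tau|^2},\qquad
 \mathsf Y=\frac{\tau_\xi\partial_v-\tau_v\partial_\xi}{|\nabla\tau|^2}
\end{equation}
satisfy $\mathsf D\tau=1$, $\mathsf Dz=v$, $\mathsf Y\tau=0$ and
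$\mathsf Yz=\xi/4$. Hence $(z,\tau)$ are local coordinates, and
\begin{equation}\label{eq:frame2}
 \mathsf D=\partial_\tau+v\partial_z,\qquad \mathsf Y=\frac\xi4\,\partial_z .
\end{equation}
By \eqref{eq:frame}, $\mathsf D\xi=\mathsf Yv$ and $\mathsf Dv=-\mathsf Y\xi$.
These identities read $\mathsf DA_0=-A_0v_z$ and $\mathsf Dv=-(\xi^2/8)_z$, which
is \eqref{eq:long}.

On each negative level curve of $\tau$, the function $z$ increases strictly, by a
total of one. So it maps the curve bijectively onto $\TT$. For large $R$,
Lemma~\ref{lem:green} gives $|\partial_\vartheta z|\le CR^{1-a}$, and hence
$|z|\le CR^{1-a}$. Closing $\partial\DD$ by a large arc shows that $z$ increases
by one along $\partial\DD$. It tends to zero at both ends, so it maps
$\partial\DD$ bijectively onto $\TT\setminus\{0\}$.

For large $R$ we have $|\tau|\le CR^{-a}$ and $|z|\le CR^{1-a}$. On the two sides
of the sector, $|z|$ is the integral of $\frac\xi4|\nabla\tau|\asymp R^{-a}$ from
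$R$ to infinity. Thus $|z|\ge cR^{1-a}$ there, and also within a small fixed angle
of the sides. In the rest of the sector, $|\tau|\ge cR^{-a}$. This proves the first
line of \eqref{eq:scales} for large $R$, and compactness gives the remaining range.
The second line follows from Lemma~\ref{lem:green}(a).
\end{proof}

From now on we identify functions of $X$ with functions of $(z,\tau)$. Parity in
$v$ is the same as parity in $z$. Define
\[
 M_0(z,\tau)=\int_0^zA_0(z',\tau)\,dz' .
\]
Since $v=0$ at $z=0$, \eqref{eq:long} gives $\partial_\tau M_0=-A_0v$. The
integral of $A_0$ over a period is constant and tends to one as
$\tau\to-\infty$. Hence $M_0-z$ is periodic and odd.

\subsection{Coefficient classes}

\begin{definition}
A smooth function $F$ on $\DD^*$ belongs to $S^\alpha$ if there is a constant
$F_*$ such that, for every $k\ge0$ and $0<\beta<1$,
\[
 \varrho^k|\nabla^kF|\le C_kR^\alpha\quad(\varrho\ge1),\qquad
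 \varrho^k|\nabla^k(F-F_*)|\le C_{k,\beta}\,\varrho^\beta\quad(\varrho\le1).
\]
\end{definition}

Thus $\alpha$ is the growth order at the pinch, and $F_*$ is the limit as
$\tau\to-\infty$. The classes increase with $\alpha$, and orders add under
multiplication. We have $\xi^\alpha\in S^\alpha$ and $v\in S^1$. By
\eqref{eq:frame}, \eqref{eq:frame2} and Lemma~\ref{lem:green}(c),
\begin{equation}\label{eq:orders}
 \partial_\tau:S^\alpha\to S^{\alpha+a},\qquad
 \partial_z:S^\alpha\to S^{\alpha+a-1}.
\end{equation}
Every function in the range of these two operators has $F_*=0$. So does every odd
element of $S^\alpha$.

\section{The correction operator}\label{sec:operator}

For a perturbation $m(z,\tau)$ of $M_0$, put
\begin{equation}\label{eq:AV}
 A=A_0+m_z,\qquad V=\frac{A_0v-m_\tau}{A},\qquad
 \mathcal E(m)=V_\tau+VV_z+(A^{-1/2})_z .
\end{equation}
The pair $(A,V)$ satisfies the first equation of \eqref{eq:long} for every $m$,
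and $\mathcal E(0)=0$. Let $\mathcal E'$ be the linearization of $\mathcal E$ at zero.

\subsection{The linearized equation}

\begin{lemma}\label{lem:linear}
For every smooth $y$, we have $\mathcal E'(-A_0y)=|\nabla\tau|^{-2}\mathscr Ly$.
\end{lemma}
\begin{proof}
Let $H=A_0^{-1/2}=\xi^2/8$. For $m=-A_0y$, the variations of $V$ and $A^{-1/2}$ are
$\mathsf Dy-v_zy$ and $\frac12Hy_z-H_zy$. Using
$\mathsf Dv_z+v_z^2=-H_{zz}$, we obtain
\[
 \mathcal E'(-A_0y)=\mathsf D^2y+\tfrac12Hy_{zz}-\tfrac12H_zy_z .
\]
This operator has no term of order zero, and its principal part is that of
$\mathsf D^2+\mathsf Y^2$. The fields $\mathsf D,\mathsf Y$ are orthogonal and
have length $|\nabla\tau|^{-1}$. So the operator has the form
$|\nabla\tau|^{-2}(\Delta+B_1\partial_\xi+B_2\partial_v)$.

It annihilates $y=v$, because $m=\partial_\tau M_0$ is a time translation. It
annihilates $y=\xi^4$, because then $m$ is constant. These two facts give $B_2=0$
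and $B_1=-3/\xi$.
\end{proof}

\subsection{An inverse with prescribed decay at the pinch}

\begin{proposition}[Right inverse]\label{prop:inverse}
Let $\alpha<2a$ and $\alpha-2a\notin\ZZ$. For every odd $g\in S^\alpha$ there is
an odd $m\in S^{\alpha-2a-4}$ with $\mathcal E'm=g$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:linear}, it suffices to find an odd $y\in S^{\alpha-2a}$ with
\[
 \mathscr Ly=F:=|\nabla\tau|^2g .
\]
Since $g_*=0$, Lemma~\ref{lem:green}(c) gives
\begin{equation}\label{eq:source}
 \varrho^k|\nabla^kF|\le C_kR^{\alpha-2a-2}\quad(\varrho\ge1),\qquad
 \varrho^k|\nabla^kF|\le C_{k,\beta}\,\varrho^{\beta-2}\quad(\varrho\le1).
\end{equation}
Extend $F$ across $\partial\DD$ by Seeley's operator \cite{Seeley}, acting in
$\vartheta$ for large $R$, and cut it off in a slightly larger rounded sector.
The extension can be taken odd. It satisfies \eqref{eq:source} and is supported
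where $\xi\ge cR\ge c'>0$.

A direct computation gives
\[
 \mathscr L(\xi^4\tilde y)=\xi^4\Big(\tilde y_{\xi\xi}+\frac5\xi\tilde y_\xi
 +\tilde y_{vv}\Big).
\]
The bracket is the Laplacian of $\RR^6\times\RR$ on functions of $(|x'|,v)$, with
$\xi=|x'|$. The source $\xi^{-4}F$ is locally integrable on $\RR^7$ and decays with
the noninteger exponent $2a+6-\alpha>2$. Lemma~\ref{lem:newton} gives a solution
$\tilde y$ outside the origin. It is radial in $x'$, odd in $v$, and
$O(R^{\alpha-2a-4})$ at infinity. Put $y=\xi^4\tilde y$. Since the origin lies
outside $\overline\DD$, we have $\mathscr Ly=F$ near $\overline\DD$, and
$y=O(R^{\alpha-2a})$.

Near $X_0$, \eqref{eq:source} gives $F\in L^q$ for every $q<2$. Thus
$y\in W^{2,q}$ there. In two dimensions this gives $y\in C^{0,\beta}$ for every
$\beta<1$. By oddness $y(X_0)=0$, and so $|y|\le C_\beta\varrho^\beta$. Interior
estimates on discs of radius $c\varrho$, together with \eqref{eq:source}, now give
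all the derivative bounds for $y\in S^{\alpha-2a}$.
\end{proof}

\section{The radial expansion to all orders}\label{sec:series}

Fix $\kappa$ such that
\begin{equation}\label{eq:kappa}
 0<\kappa\le2-a,\qquad a+n\kappa\notin\ZZ\quad(n=1,2,\dots).
\end{equation}
The second condition excludes only countably many values. Each power of $\eps$
will gain a factor $R^{-\kappa}$ at the pinch.

\subsection{Formal series and their orders}

Let $\FF^\alpha$ be the space of formal series
\[
 F=\sum_{n\ge0}\eps^nF_n,\qquad F_n=\sum_{k=0}^{k_n}F_{nk}\,s^k,\qquad
 F_{nk}\in S^{\alpha+4k-n\kappa}.
\]
We say that $F$ has order $\alpha$. Orders add under multiplication. The operations
$\partial_\tau$, $\partial_z$, $\partial_s$, $\int_0^s$ and multiplication by
$\eps$ change the order by $a$, $a-1$, $4$, $-4$ and $\kappa$, respectively.

Let $m\in\FF^{-3-a}$ be independent of $s$, with $m_0=0$, and define $A,V$ by
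\eqref{eq:AV}. Then $A\in\FF^{-4}$ has leading coefficient $A_0=64\xi^{-4}$.
By the binomial series, $A^c\in\FF^{-4c}$ for real $c$, and so $V\in\FF^1$.
Substitution of $s=A$ preserves orders, as does the sectional mean
\[
 \langle F\rangle=A^{-1}\int_0^AF\,ds .
\]
The series $\eps^2h_z^2=\eps^2A_z^2/(4A)$ has order $2\kappa+2a-6\le0$ and no
constant term. Hence all powers of $1\pm\eps^2h_z^2$ belong to $\FF^0$.

We write the tangential condition in terms of $\zeta$. By \eqref{eq:traces},
\begin{equation}\label{eq:T}
 \mathcal G=(4A-\eps^2A_z^2)\big(\zeta|_{s=A}-\eps^2\mathcal T\big),\qquad
 \mathcal T=\Big[-2b_z-\frac{4A_z(b+2sb_s-w_z)}{4A-\eps^2A_z^2}\Big]_{s=A}.
\end{equation}
Suppose $w\in\FF^1$ and $p\in\FF^2$, and put $b=-(2s)^{-1}\int_0^sw_z\,ds'$. The
rules above give these orders:
\begin{equation}\label{eq:table}
\begin{array}{c|cccccc}
 \text{series}& b&\mathcal N&\mathcal N^r&\mathcal T&\mathcal U&\mathcal K\\ \hline
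 \text{order}& a&a+1&2a&2a-1&a&2
\end{array}
\end{equation}

\subsection{The recursion}

\begin{proposition}[Formal solution]\label{prop:formal}
There are $m\in\FF^{-3-a}$, independent of $s$, and $w\in\FF^1$, $p\in\FF^2$, with
\[
 m_0=0,\qquad w_0=v,\qquad p_0=A_0^{-1/2},
\]
such that $M=M_0+m$, $\psi=\int_0^sw\,ds'$ and $p$ satisfy $\NS(u,p)=0$ and
\eqref{eq:bc} as formal identities. The series $m,w$ are odd and $p$ is even.
All coefficients of $m_n,w_n,p_n$ with $n\ge1$ have $F_*=0$.
\end{proposition}
\begin{proof}
Treat $\zeta\in\FF^5$ as a fourth unknown. We solve the system
\begin{align}
 w&=V+J-\langle J\rangle,\qquad
   J=\frac12\int_0^s(\zeta+\eps^2b_z)\,ds',\label{eq:s1}\\
 p&=\mathcal K+2\nu\eps\,\mathcal U
   +\frac12\int_s^A(\eps^2\mathcal N^r+\nu\eps\zeta_z)\,ds',\label{eq:s2}\\
 \zeta&=\begin{cases}\displaystyle
   \eps^2\mathcal T+\frac{\eps}{2\nu s}\int_0^s
      (\mathcal N-\langle\mathcal N\rangle)\,ds',&\nu>0,\\[6pt]
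   0,&\nu=0,\end{cases}\label{eq:s3}\\
 \langle\mathcal N\rangle&=2\nu\eps\,\mathcal T .\label{eq:s4}
\end{align}

\emph{The system implies the equations.} By \eqref{eq:s1},
$\zeta=2w_s-\eps^2b_z$ and $\psi|_{s=A}=AV=-M_\tau$. Equation \eqref{eq:s2} gives
the normal stress condition and cancels the radial part of \eqref{eq:residual}.
If $\nu>0$, then \eqref{eq:s3} gives $\zeta|_{s=A}=\eps^2\mathcal T$, so
$\mathcal G=0$ by \eqref{eq:T}. With \eqref{eq:s4} it also gives
\[
 2\nu(s\zeta)_s=2\nu\eps^2\mathcal T+\eps(\mathcal N-\langle\mathcal N\rangle)
 =\eps\mathcal N ,
\]
which is the axial equation. If $\nu=0$, then \eqref{eq:irrot} gives
$\mathcal N_s=0$. Hence $\mathcal N=\langle\mathcal N\rangle=0$.

\emph{The system preserves the orders.} By \eqref{eq:table}, the terms
\[
 \eps^2b_z,\quad \eps^2\mathcal T,\quad \eps\mathcal N;\qquad
 \eps\,\mathcal U,\quad \eps^2\!\int\mathcal N^r,\quad \eps\!\int\zeta_z;\qquad
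 \eps\mathcal T
\]
have orders
\[
 2(\kappa+a)-1,\quad 2(\kappa+a)-1,\quad \kappa+a+1;\qquad
 \kappa+a,\quad 2(\kappa+a)-4,\quad \kappa+a;\qquad \kappa+2a-1 .
\]
Since $\kappa+a\le2$, the three groups have orders at most $5$, $2$ and $a+1$.
Thus the two sides of \eqref{eq:s1}, \eqref{eq:s2}, \eqref{eq:s3} and
\eqref{eq:s4} lie in $\FF^1$, $\FF^2$, $\FF^5$ and $\FF^{a+1}$, respectively.
The equations also respect the stated parities, with $\zeta$ odd.

\emph{Solution of the system.} The stated leading coefficients and $\zeta_0=0$
solve it at order $\eps^0$, by Proposition~\ref{prop:background}. Suppose all
coefficients of index less than $n$ are known, where $n\ge1$. The right side of
\eqref{eq:s3} has a factor $\eps$, so it determines $\zeta_n$. Put
\[
 \tilde w=w-V,\qquad \tilde p=p-A^{-1/2}.
\]
Since $J_0=0$, equation \eqref{eq:s1} gives $\tilde w_0=0$ and determines
$\tilde w_n$ without using $m_n$. In \eqref{eq:s2}, every term of $\tilde p$ has a
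factor $\eps$. So $\tilde p_0=0$, and $\tilde p_n$ is also known. Now
\[
 \mathcal N=\mathcal E(m)+\tilde w_\tau+2sb\tilde w_s+(V\tilde w)_z
 +\tilde w\tilde w_z+\tilde p_z .
\]
Each term after the first contains $\tilde w$ or $\tilde p$. Hence the $n$th
coefficient of its sectional mean is known. The $n$th coefficient of
\eqref{eq:s4} therefore has the form
\[
 \mathcal E'm_n=g_n,\qquad g_n\in S^{a+1-n\kappa}\ \text{known and odd}.
\]
By \eqref{eq:kappa}, Proposition~\ref{prop:inverse} applies and gives an odd
$m_n\in S^{-3-a-n\kappa}$. This determines $w_n$ and $p_n$ and completes the induction.

The coefficients of $m$ and $w$ have $F_*=0$ because they are odd. For $n\ge1$,
every term of $p_n$ in \eqref{eq:s2} contains a $z$ or $\tau$ derivative; recall
that $b$ is built from $w_z$. So its coefficients also have $F_*=0$.
\end{proof}

\begin{remark}
The first correction in \eqref{eq:s4} is
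$\mathcal E=3\nu\eps A^{-1}(AV_z)_z+O(\eps^2)$, the viscous model of \cite{ED}.
At the pinch this term has relative size $\eps R^{a-2}$. This is why we take
$\gamma>1$.
\end{remark}

\section{The physical force and finite-time breakup}\label{sec:force}

\subsection{Summation and the seed of the instability}

We work on the region $0\le s\le4A_0$, with $\eps$ small. The local small parameter is
\[
 \eps_R=\eps R^{-\kappa}.
\]
Let $\mathscr D$ denote any composition of $R^{-4}\partial_s$,
$R^{1-a}\partial_z$ and $R^{-a}\partial_\tau$. A family of functions $F^\eps$
\emph{realizes} $F\in\FF^\alpha$ if, for all $\mathscr D$ and $N$,
\begin{equation}\label{eq:realize}
 \Big|\mathscr D\Big(F^\eps-\sum_{n<N}\eps^nF_n\Big)\Big|\le CR^\alpha\eps_R^N .
\end{equation}
We call a family \emph{negligible} if each of its derivatives in $(s,z,\tau)$ is
$O(\eps^NR^{-N})$ for every $N$. An ordinary derivative costs a fixed power of $R$.
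Hence every realization of the zero series is negligible.

\begin{proposition}[Fields with a negligible residual]\label{prop:fields}
For small $\eps$ there are smooth $M,\psi,p$, with $M-z$, $\psi$ and $p$ periodic
in $z$ and $M$ odd, which satisfy \eqref{eq:bc} exactly and have the following
properties.
\begin{enumerate}
\item[(a)] We have $A/A_0=1+O(\eps)$, $w=v+O(\eps R)$ and $b=O(R^a)$.
\item[(b)] For $\tau\le-\log^2\eps$, we have $A=1$, $u=0$ and $p=1$.
\item[(c)] Both scalar coefficients of $\NS(u,p)$ in \eqref{eq:residual} are
negligible.
\end{enumerate}
\end{proposition}
\begin{proof}
Realize the series $m,w,p$ of Proposition~\ref{prop:formal} by
Lemma~\ref{lem:sum}, and keep the same letters. Put $M=M_0+m$, $A=M_z$ and
$\psi=\int_0^sw\,ds'$. Then (a) holds, and $\eps^2h_z^2=O(\eps_R^2)$.

The relation \eqref{eq:realize} is preserved by sums, products, derivatives, and
integration or averaging over $[0,s]$. By Taylor's formula it is also preserved by
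powers of $A$ and of $1\pm\eps^2h_z^2$, and by the substitution $s=A$. These are
the only operations in \eqref{eq:residual} and \eqref{eq:bc}. The two residual
coefficients and the three boundary defects therefore realize the zero series.
Thus they are negligible.

We next switch the motion on. By \eqref{eq:scales} and Lemma~\ref{lem:sum}, the
functions $M-z$, $\psi$, $p-1$ and all their derivatives are $O(e^{c\tau/2})$ for
$\tau\le-1$, uniformly in $\eps$. Multiply these three functions by
$\chi_1(\tau+\log^2\eps)$, where $\chi_1$ is smooth, zero on $(-\infty,0]$ and one
on $[1,\infty)$. This gives (b). In the transition strip $R\asymp1$, and the fields
differ from the cylinder at rest by $O(\exp(-\frac c2\log^2\eps))$, with all
derivatives. The cylinder is an exact solution, so the residual and the defects
remain negligible.

Finally apply Lemma~\ref{lem:bc}. The formulas in its proof show successively that
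$k_1,k_2,k_3$ are negligible, since all other factors and their derivatives are
bounded by powers of $R$. These corrections vanish for $\tau\le-\log^2\eps$. They
preserve (a), (b) and (c), and give \eqref{eq:bc} exactly.
\end{proof}

\subsection{The force}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the fields of Proposition~\ref{prop:fields} with $\eps=1/L$. Time $t=0$
corresponds to $\tau=-1-\log^2\eps$, so (i) holds. For $t<T$ define
\begin{equation}\label{eq:force}
 f=\chi(s/A)\,\NS(u,p),
\end{equation}
extended by zero for $s\ge2A$. This is legitimate because $2A\le4A_0$. The cutoff
equals one on $\overline{\Omega_t}$, and \eqref{eq:bc} holds. Hence we have a
smooth solution of \eqref{eq:NS}.

The force vanishes for $t\le L$ and is supported in $r\le C$. Cartesian
derivatives are combinations of $2x_j\partial_s$, $\eps\partial_z$ and
$\eps\partial_\tau$, and derivatives of $\chi(s/A)$ cost powers of $R$. Thus
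Proposition~\ref{prop:fields}(c) gives
\begin{equation}\label{eq:flat}
 |\partial_{x,t}^\alpha f|\le C_{\alpha,N}L^{-N}R^{-N}\qquad(t<T)
\end{equation}
for every multi-index $\alpha$ and every $N$.

All fields are smooth up to $\tau=0$ where $z\ne0$. As $(z,\tau)\to(0,0)$, we have
$R\to\infty$ by \eqref{eq:scales}, so every derivative of $f$ tends to zero.
Therefore $f$ is smooth on $\RR^3\times(-\infty,T]$ and vanishes to infinite order
on $\{t=T,\ x_3\in L\ZZ\}$. Extend it to $t>T$ by Seeley's operator \cite{Seeley},
acting in $t$ at fixed $x$, with support in $t\le T+1$. This operator is bounded
on every $C^k$ and preserves periodicity and the spatial support. With
\eqref{eq:flat}, this proves (iii).

By Proposition~\ref{prop:fields}(a), $h\asymp R^{-2}$. Since $2/a=\gamma$ and
$2/(a-1)=2\gamma/(2-\gamma)$, \eqref{eq:scales} gives \eqref{eq:shape}. In the
liquid we have $|u|\le CR$, and $R\le C|\tau|^{-1/a}$ for $|\tau|\le1$. On the ray
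$\vartheta=\vartheta_0/2$ with $R$ large, we have $w\asymp R\asymp|\tau|^{-1/a}$.
This proves (ii).

For a smooth periodic solution of \eqref{eq:NS},
\[
 \frac d{dt}\Big(\frac12\int_{\Omega_t}|u|^2
 +\operatorname{area}(\partial\Omega_t)\Big)+2\nu\int_{\Omega_t}|Su|^2
 =\int_{\Omega_t}f\cdot u .
\]
By \eqref{eq:flat}, $|f\cdot u|\le C_NL^{-N}$. One period has volume $\pi L$ and
initial area $2\pi L$. Integration over $[0,t]$ gives (iv).
\end{proof}

\subsection{Localization to a ball}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Fix one small $\eps$ and the fields $M,\psi,p$ of Proposition~\ref{prop:fields}.
Use $\tau=\eps(t-T)$ with the given $T$. The ball is described by
\[
 A_B=r_0^2-z^2/\eps^2,\qquad M_B=\int_0^zA_B\,dz',\qquad \psi=0,\qquad p=2/r_0 .
\]
Since $A\to0$ at the pinch, we can choose $0<\delta<\eps\min\{r_0,T\}$ such that
$A<A_B$ on the rectangle $|z|\le\delta$, $-\delta\le\tau\le0$. Put
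\[
 \eta=\chi(2z/\delta)\chi(2\tau/\delta),\qquad
 \eta_1=\chi(4z/\delta)\chi(4\tau/\delta),
\]
so that $\eta=1$ on the support of $\eta_1$. Define
\[
 M'=\eta M+(1-\eta)M_B,\qquad \psi'=\eta_1\psi,\qquad
 p'=\eta_1p+(1-\eta_1)\,2/r_0 .
\]
Then
\[
 A':=M'_z=\eta A+(1-\eta)A_B+\eta_z(M-M_B).
\]
Both $M$ and $M_B$ vanish at $z=0$, so $M-M_B$ has the sign of $-z$ on the
rectangle. The same is true of $\eta_z$ wherever it is nonzero. Thus the last term
is nonnegative, and $A'>0$ for $|z|<\eps r_0$, except at the pinch point.

The conditions \eqref{eq:bc} hold near the pinch point and outside the support of
$\eta$. Lemma~\ref{lem:bc} restores them in between, without changing the fields
in those two regions. Define $f$ by \eqref{eq:force} for the corrected fields.
Outside the support of $\eta$ the liquid is the ball at rest, and $f=0$. Near the
pinch point, $f$ is the force of Theorem~\ref{thm:main}. Elsewhere the fields are
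smooth up to $t=T$. Hence $f$ is smooth up to $t=T$, has bounded support, and
vanishes near $t=0$. We extend it past $T$ as before. At time $T$, the function
$A'$ vanishes in $|z|<\eps r_0$ only at $z=0$, and near that point it obeys
\eqref{eq:shape}.
\end{proof}

\appendix
\section{Newton potentials and asymptotic sums}\label{app}

\begin{lemma}[Newton potential with fast decay]\label{lem:newton}
Let $q>2$ be a noninteger. Let $F\in L^1_{\rm loc}(\RR^7)$ satisfy
$|F(x)|\le C|x|^{-q}$ for large $|x|$. There is a solution of $\Delta y=F$ on
$\RR^7\setminus\{0\}$ with $|y(x)|\le C|x|^{2-q}$ for large $|x|$. The map
$F\mapsto y$ is linear and commutes with orthogonal transformations.
\end{lemma}
\begin{proof}
Let $\Gamma=-c|x|^{-5}$ be the fundamental solution. Let $j_0$ be the least
nonnegative integer greater than $q-7$. Denote by $P(x,x')$ the sum of the Taylor
terms of $x'\mapsto\Gamma(x-x')$ at zero of degree less than $j_0$. Put
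\[
 y(x)=\int\big(\Gamma(x-x')-P(x,x')\big)F(x')\,dx' .
\]
The polynomial $P$ is harmonic in $x\ne0$, and the kernel is invariant under
orthogonal transformations. For $|x'|\le|x|/2$ the kernel is
$O(|x'|^{j_0}|x|^{-5-j_0})$. This region contributes $O(|x|^{2-q})$ because
$j_0>q-7$. For $|x'|\ge|x|/2$, the term $\Gamma$ contributes $O(|x|^{2-q})$
because $q>2$. A Taylor term of degree $j<j_0$ is $O(|x'|^j|x|^{-5-j})$. It
contributes the same amount because $j<q-7$.
\end{proof}

\begin{lemma}[Summation]\label{lem:sum}
Let $F\in\FF^\alpha$, and suppose all coefficients of $F_n$ have $F_*=0$ for
$n\ge1$. Then $F$ has a smooth realization $F^\eps$, which has the parity of $F$
and is independent of $s$ if $F$ is. For every $\mathscr D$ it satisfies
\[
 |\mathscr D(F^\eps-F_0)|\le CR^\alpha\eps_R\min\{1,\varrho^{1/2}\}.
\]
\end{lemma}
\begin{proof}
On $0\le s\le4A_0$, the definition of $\FF^\alpha$ and \eqref{eq:orders} give
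\[
 |\mathscr D(\eps^nF_n)|\le C_{n,\mathscr D}R^\alpha\eps_R^n
 \min\{1,\varrho^{1/2}\}\qquad(n\ge1).
\]
Each $\mathscr D$ derivative of $\chi(\eps_R/\delta_n)$ is bounded independently of
$\eps$ and $\delta_n$. Choose $\delta_n\downarrow0$ so fast that
\[
 \big|\mathscr D\big(\chi(\eps_R/\delta_n)\eps^nF_n\big)\big|
 \le2^{-n}R^\alpha\eps_R^{n-1}\min\{1,\varrho^{1/2}\}
\]
for all compositions of length at most $n$. Set
\[
 F^\eps=F_0+\sum_{n\ge1}\chi(\eps_R/\delta_n)\,\eps^nF_n .
\]
For fixed $\eps$, the sum is finite on bounded ranges of $R$. Fix $\mathscr D$ and
$N\ge1$. The terms whose index exceeds both $N$ and the length of $\mathscr D$ sum
to $O(R^\alpha\eps_R^N\min\{1,\varrho^{1/2}\})$. The finitely many other terms with
$n\ge N$ obey the same bound. Taking $N=1$ gives the stated estimate. For $n<N$, the
factor $1-\chi(\eps_R/\delta_n)$ is supported where $\eps_R\ge\delta_n$, so it
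contributes $O(R^\alpha\eps_R^N)$. This proves \eqref{eq:realize}.
\end{proof}

\end{document}
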